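\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\K}{K}

\title[Strange duality in all ranks]{Strange duality in all ranks\\ over general rational surfaces}
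\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Le Potier's strange duality in all positive ranks over blowups of the plane at any number of very general points, over Hirzebruch surfaces, and over rational surfaces with nef anticanonical class. We assume that the sum of the slopes lies in a suitable cone and that the discriminants exceed a bound which is independent of the ranks. In particular, theta functions span the sections of every power of the determinant line bundle. The proof recovers a section from a residue on a Quot space of complexes. We also show that no such bound exists in general: over a blowup of the plane at 15 points of a quartic, the conjecture fails for arbitrarily large discriminants.
\end{abstract}
\maketitle

\section{Introduction}

Le Potier \cite{LP05} conjectured that the spaces of generalized theta functions on two orthogonal moduli spaces of sheaves over a surface are dual to each other. Over curves, this is a theorem of Belkale \cite{Bel08} and Marian--Oprea \cite{MO07}, valid for every rank and every level. Over surfaces, it is known for pairs of Hilbert schemes \cite{MO08}, and in many cases over K3 and elliptic surfaces, where Fourier--Mukai transforms reduce it to rank one \cite{MO13,Mak21}. Over $\bp^2$, there are results when one class has rank zero \cite{Dan02,Abe10,Yua21} and for moduli spaces of height zero \cite{Abe15}.

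Bertram, Goller, and Johnson \cite{BGJ16} approached rational surfaces through finite Quot schemes. Goller and Lin \cite{GL22} carried this out over $\bp^2$ and over certain blowups of Hirzebruch surfaces. They showed that the strange morphism is injective when one class has rank one and the other has sufficiently positive determinant, where the required positivity grows with the rank. Here we prove that it is an isomorphism, for arbitrary positive ranks on both sides, under conditions which do not involve the ranks. The surfaces we treat include a very general member of every deformation family of rational surfaces.

\medskip

Let $S$ be a smooth projective rational surface over $\mathbb C$ with canonical class $K$. For $u\in\K(S)$ of positive rank, the total slope and the discriminant are
\[
\nu(u)=\frac{c_1(u)}{\rk u},\qquad \Delta(u)=\frac{\nu(u)^2}{2}-\frac{\ch_2(u)}{\rk u}.
\]
Neither changes when $u$ is replaced by a multiple. Fix a polarization $H_0$ with $K\cdot H_0<0$, and let $M(u)$ be the stack of Gieseker semistable sheaves of class $u$.

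Let $\sigma$ and $\rho$ have positive rank, with $\chi(\sigma\cdot\rho)=0$ and $\nu(\sigma)+\nu(\rho)$ ample. For $(E,F)\in M(\sigma)\times M(\rho)$, the complex $R\Gamma(E\otimes^L F)$ lies in degrees $0$ and $1$. Its inverse determinant $\Theta_\rho\boxtimes\Theta_\sigma$ therefore has a canonical section $\theta$, which vanishes where the complex is not acyclic. This section defines the \emph{strange morphism}
\[
\SD_{\sigma,\rho}\colon H^0(M(\rho),\Theta_\sigma)^*\to H^0(M(\sigma),\Theta_\rho).
\]
When the line bundles descend to the coarse moduli spaces, these are the usual spaces of sections. The conjecture says that $\SD_{\sigma,\rho}$ is an isomorphism if it is nonzero.

We consider the following surfaces, each with an open cone $\mathcal C(S)$ of ample classes.
\begin{enumerate}[(a)]
\item $S$ is the blowup of $\bp^2$ at any positive number of very general points, and $\mathcal C(S)$ consists of the ample classes $H$ with $H\cdot(K+A)<0$. Here $A$ is the class of the lines through the first point.
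\item $S$ is a Hirzebruch surface, and $\mathcal C(S)$ is the ample cone.
\item $S$ is rational with $-K$ nef, and $\mathcal C(S)$ is the ample cone.
\end{enumerate}
The inequality in (a) is Walter's condition for irreducibility of the moduli spaces \cite{Wal98}, and it is also imposed in \cite{GL22}.

\begin{thm}\label{thm:main}
Let $S$ be as in {\rm (a)}, {\rm (b)}, or {\rm (c)}, and let $\Sigma$ be the cone over a compact convex subset of $\mathcal C(S)$. There is a constant $\delta=\delta(S,\Sigma)$ with the following property. Let $H_0\in\Sigma$ be a polarization, and let $\sigma,\rho$ be classes of arbitrary positive ranks such that
\[
\chi(\sigma\cdot\rho)=0,\qquad \nu(\sigma)+\nu(\rho)\in\Sigma,\qquad \Delta(\sigma),\Delta(\rho)\geqslant\delta .
\]
Then $M(\sigma)$ and $M(\rho)$ are non-empty and $\SD_{\sigma,\rho}$ is an isomorphism.
\end{thm}

The classes need not be primitive, and $H_0$ need not be general. Since the hypotheses are preserved by scaling either class, we obtain all levels at once, as over curves.

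\begin{cor}
Under the same hypotheses, for all $j,k\geqslant1$,
\[
H^0(M(k\rho),\Theta_\sigma^{\otimes j})^*\cong H^0(M(j\sigma),\Theta_\rho^{\otimes k}).
\]
In particular, $H^0(M(\sigma),\Theta_\rho^{\otimes k})$ is spanned by the sections $\theta(-,F)$ for $F\in M(k\rho)$.
\end{cor}

The existence of a bound independent of the ranks depends on the surface and on the slope.

\begin{thm}\label{thm:failure}
Let $S$ be the blowup of $\bp^2$ at $15$ very general points of a smooth quartic, and let $H_0\cdot(K+A)<0$. There are orthogonal rank one classes $\sigma,\rho$, with $\nu(\sigma)+\nu(\rho)$ ample and both discriminants arbitrarily large, such that $\SD_{\sigma,k\rho}$ is nonzero but is not an isomorphism for all $k\gg0$.
\end{thm}

We do not treat rank zero, small discriminants, or the remaining special rational surfaces. We also do not decide in general when the two spaces in Theorem~\ref{thm:main} are nonzero; see Remark~\ref{rem:nonzero} for a range where they are.

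Here is an outline of the proof of Theorem~\ref{thm:main}. The pair $(\sigma,\rho)$ determines a Bridgeland stability condition. Fix a general sheaf $E_1$ of class $\sigma$, and let $G$ be the derived dual of an object of class $\rho$. In a suitable heart, the quotients of $G\oplus E_1$ of class $\sigma$ form a proper derived space of virtual dimension zero, whose canonical bundle is the theta line bundle. Its Serre trace pairs sections of $\Theta_\sigma$ with sections of $\Theta_\rho$. The pairing does not depend on $G$, because $G$ moves in a proper family. On the other hand, pairing a section with the theta function of $G$ gives its value at $G$, up to a nonzero factor. This bounds the rank of the strange morphism from below. We never need the Quot space to be finite, and we do not count its points. The main task is to extend sections of $\Theta_\sigma$ over all the kernels of the quotients, which can be very unstable. We do this by wall-crossing, where the Hodge index theorem shows that no wall changes the space of sections.

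The use of Quot schemes of expected dimension zero comes from \cite{MO07,BGJ16,GL22}, and it has a counterpart for quivers in \cite{DSW07}. Following sections across walls goes back to Thaddeus \cite{Tha94} and Teleman \cite{Tel00}. We use Halpern-Leistner's derived form of Teleman's theorem \cite{HL15,HL20}.

\medskip

In \S~\ref{sec:sheaves}, we give two dimension estimates for stacks of sheaves. In \S~\ref{sec:derived}, we collect what we need on stability conditions and derived stacks. In \S~\ref{sec:compare}, we compare Bridgeland stability with slope stability, uniformly in the rank. We prove Theorem~\ref{thm:main} in \S~\ref{sec:sd} and Theorem~\ref{thm:failure} in \S~\ref{sec:failure}.

\section{Sheaves on rational surfaces}\label{sec:sheaves}

We estimate the dimensions of the loci of unstable sheaves and of one-dimensional sheaves. The second estimate is the reason for the list (a)--(c).

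\subsection{Conventions}
Let $\Sigma$ be the cone over a compact convex set of ample classes on which $K$ is negative. The constants in $O(\cdot)$, and the small positive constants denoted $c$, depend only on $S$ and $\Sigma$. We scale polarizations $H\in\Sigma$ so that $H^2=1$. We write $D^\perp$ for the component of a divisor class $D$ orthogonal to $H$, and $|D^\perp|^2=-(D^\perp)^2$. By Kleiman's criterion, a nonzero effective divisor $C$ satisfies
\begin{equation}\label{eq:kleiman}
H\cdot C\geqslant c,\qquad |C^\perp|=O(H\cdot C).
\end{equation}

On $\K(S)$, set $\langle x,y\rangle=c_1(x)c_1(y)-\rk(x)\ch_2(y)-\rk(y)\ch_2(x)$. This form is invariant under twisting, and $\langle u,u\rangle=2(\rk u)^2\Delta(u)$. The Bogomolov inequality says that $\langle x,x\rangle\geqslant0$ for slope semistable sheaves. Riemann--Roch reads
\begin{equation}\label{eq:rr}
\chi(x,y)=-\langle x,y\rangle-\tfrac12K\cdot\big(\rk(x)c_1(y)-\rk(y)c_1(x)\big)+\rk(x)\rk(y).
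\end{equation}
We abbreviate $X\otimes\oo(K)$ to $XK$, so that Serre duality gives $\chi(x,y)=\chi(y,xK)$.

Consider objects of class $u$, in $\Coh(S)$ or in another heart, which have an increasing filtration with factors $F_1,\dots,F_p$ of classes $f_1,\dots,f_p$. Suppose $\Ext^{\geqslant2}(F_j,F_i)=0$ for $i<j$, and suppose $F_i$ moves in a stack of dimension $-\chi(f_i,f_i)+\eta_i$. Counting extensions shows that these objects form a locus of dimension at most
\begin{equation}\label{eq:count}
-\chi(u,u)+\sum_{i<j}\chi(f_i,f_j)+\sum_i\eta_i .
\end{equation}

\subsection{Slope stability}
Let $\cS_H(u)$ be the stack of torsion-free slope semistable sheaves of class $u$. Since $K\cdot H<0$, it is smooth of dimension $-\chi(u,u)$. The following is in the spirit of the estimate in \cite[\S~6.1]{GL22}.

\begin{lem}\label{lem:slope}
There is a constant $\delta$ such that the following holds when $\rk u>0$ and $\Delta(u)\geqslant\delta$. For polarizations $H,H'\in\Sigma$, the stack $\cS_H(u)$ is non-empty, and the locus in it of sheaves that are not slope stable for $H'$ has codimension $\geqslant2$.
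\end{lem}

\begin{proof}
Write $n=\rk u$ and $\Delta=\Delta(u)$. Consider filtrations with at least two factors, all slope semistable for $H$, whose slopes are non-increasing and differ by $O(1)$. Let $r_i$ be their ranks, and put
\[
r_*=\max r_i,\qquad \zeta_i=(\nu(f_i)-\nu(u))^\perp,\qquad \Xi=\sum r_i|\zeta_i|^2 .
\]
By the Bogomolov inequality,
\[
0\leqslant\frac1{r_*}\sum\langle f_i,f_i\rangle\leqslant\sum\frac{\langle f_i,f_i\rangle}{r_i}=2n\Delta+\sum r_i(\nu(f_i)-\nu(u))^2=2n\Delta-\Xi+O(n-r_*).
\]
Thus $\Xi\leqslant3n\Delta$, and
\[
2\sum_{i<j}\langle f_i,f_j\rangle\geqslant 2n\Delta(n-r_*)+r_*\Xi-O(n(n-r_*)).
\]
The remaining terms of (\ref{eq:rr}) contribute $O\big(\sum r_i(n-r_i)(1+|\zeta_i|)\big)$ to $\sum_{i<j}\chi(f_i,f_j)$. We have $\sum r_i(n-r_i)\leqslant2n(n-r_*)$ and $|\zeta_i|\leqslant\Delta^{1/2}+\Delta^{-1/2}|\zeta_i|^2$, and also $n\Xi\leqslant r_*\Xi+3n\Delta(n-r_*)$. So the contribution is $O(\Delta^{-1/2})(n\Delta(n-r_*)+r_*\Xi)$. For large $\Delta$, (\ref{eq:count}) shows that sheaves with such a filtration form a locus of dimension at most $-\chi(u,u)-2$.

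This proves the codimension statement for $H'=H$. The segment from $H$ to $H'$ meets finitely many walls \cite[\S~4.C]{HuL10}. Applying the case just proved at each wall gives the statement for all $H'$.

Finally, choose line bundles $L_1,\dots,L_n$ at distance $O(1)$ from $\nu(u)$ whose classes add up to $c_1(u)$. A subsheaf of $\bigoplus L_i$ of suitable finite colength has class $u$. Its small deformations form a stack of dimension at least $-\chi(u,u)$, and their Harder--Narasimhan slopes differ by $O(1)$. By the estimate, a general one is slope stable.
\end{proof}

If $S$ has a ruling with fiber class $A$ and $H\cdot(K+A)<0$, the stack of slope stable sheaves is irreducible \cite[Theorem 1]{Wal98}. The same is true on $\bp^2$ \cite{LP97}. In cases (a) and (b), this inequality holds on $\mathcal C(S)$. In case (c), for $S\neq\bp^2$, we enlarge $\Sigma$ to contain a class satisfying it. Thus in all three cases $\cS_H(u)$ is irreducible for $H\in\Sigma$ and $\Delta(u)\geqslant\delta$.

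\subsection{One-dimensional sheaves}
Let $C_0$ be an integral curve on a smooth projective surface. By a theorem of Yuan \cite[Theorem 4.1]{Yua23}, the stack of pure sheaves with support cycle $nC_0$ and fixed Euler characteristic has dimension at most
\begin{equation}\label{eq:yuan}
\tfrac12n^2\big(C_0^2+(K\cdot C_0)_+\big),\qquad\text{where } a_+=\max(a,0).
\end{equation}

\begin{lem}\label{lem:torsion}
Let $S$ and $\Sigma$ be as in Theorem~\ref{thm:main}, and let $H\in\Sigma$. Let $C$ be an effective class with $d=H\cdot C$, and suppose $\lambda H-C$ is pseudoeffective. The stack of pure one-dimensional sheaves with first Chern class $C$ has dimension at most
\[
\lambda d-c\,d(\lambda-d)+O(d).
\]
\end{lem}

\begin{proof}
Put $D=\lambda H$, and stratify by the type $\sum n_iC_i$ of the support cycle. Riemann--Roch and Clifford's theorem on the integral curve $C_i$ give $\dim|C_i|\leqslant\frac12(C_i^2)_++O(H\cdot C_i)$. Filter a sheaf by the components of its support. By (\ref{eq:count}) and (\ref{eq:yuan}), a stratum has dimension at most
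\begin{equation}\label{eq:stratum}
\tfrac12C^2+\tfrac12\sum_i\big((C_i^2)_++n_i^2(K\cdot C_i)_+\big)+O(d).
\end{equation}

In cases (a) and (c), we claim that the $i$th term of the sum is at most $n_iC_i\cdot D$. Since $C^2\leqslant d^2$, this gives the lemma with $c=\frac12$. We will use that $n_iC_i\cdot P\leqslant D\cdot P$ for every nef class $P$. If $K\cdot C_i\leqslant0$, the claim is trivial when $C_i^2<0$, and otherwise it follows by taking $P=C_i$.

Suppose $K\cdot C_i>0$, so that we are in case (a). Every negative rational curve on $S$ is a $(-1)$-curve \cite[Proposition 2.4]{dF05}, so $p_a(C_i)\geqslant1$. Hence $\omega_{C_i}$ is globally generated. Its sections lift to $|K+C_i|$, since $H^1(K)=0$. The fixed part of $|K+C_i|$ is therefore disjoint from $C_i$. Taking $P$ to be the moving part, we get
\[
n_i(K\cdot C_i+C_i^2)\leqslant(K+C_i)\cdot D .
\]
As $K\cdot D<0$, this proves the claim when $C_i^2\geqslant0$. Otherwise, let $a$ be the degree of the image of $C_i$ in $\bp^2$, and let $m_q$ be its multiplicities. Since $\sum m_q>3a$, the image is not a line and $m_q>0$ for some $q\ne1$. By \cite[Lemma 1]{Xu94} and B\'ezout's theorem, $-C_i^2\leqslant m_q\leqslant a-m_1=A\cdot C_i$. Taking $P=A$, we conclude that
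\[
n_iK\cdot C_i\leqslant(K+A+C_i)\cdot D\leqslant C_i\cdot D .
\]

In case (b), we may assume that there is a negative section $B$, as $\bp^1\times\bp^1$ falls under (c). Write $C=nB+C'$, where the components of $C'$ are nef and $K$-negative. Then (\ref{eq:stratum}) is at most
\[
\tfrac12(C^2+C'^2-n^2B^2)+O(d)=\lambda d-nB\cdot D-C'\cdot(D-C)+O(d).
\]
Put $d'=H\cdot C'\leqslant\lambda$. We have $nB\cdot D\geqslant cn\lambda$. The number $C'\cdot(D-C)$ is non-negative, and it is at least $d'(\lambda-d)-O(n\lambda)$. Keeping a small fraction of it, we find that the two terms add up to at least $c(n+d')(\lambda-d)$ for a smaller $c$. This suffices, since $d=O(n+d')$.
\end{proof}

\section{Stability conditions and derived moduli stacks}\label{sec:derived}

We recall the standard stability conditions on $S$. We then prove a criterion for extending sections over unstable objects, and a residue formula.

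\subsection{Stability conditions}\label{ss:stab}
Our references are \cite{Bri07,MS17}. Let $H\in\Sigma$, let $B$ be a divisor class, and let $\alpha>0$. With $\ch^B=e^{-B}\ch$, put
\[
\ch_1^B(x)=d(x)H+\xi(x),\quad \xi(x)\cdot H=0,\qquad \vartheta(x)=\ch_2^B(x)-\tfrac12\alpha^2\rk x .
\]
The stability condition $\tau_{B,\alpha H}$ has central charge $Z=-\vartheta/\alpha+id$. Its heart $\Coh^B=\cP((0,1])$ is generated by torsion sheaves, slope semistable sheaves with $d>0$, and shifts $N[1]$ of slope semistable sheaves with $d\leqslant0$. Semistable classes satisfy $\langle x,x\rangle\geqslant-O(d(x)^2)$ \cite[Theorem 6.13]{MS17}. This gives the support property
\begin{equation}\label{eq:support}
\|x\|=O(|Z(x)|),\quad\text{where }\ \|x\|^2=\alpha^2(\rk x)^2+d(x)^2+|\xi(x)|^2+\alpha^{-2}\vartheta(x)^2 .
\end{equation}
The derived dual takes $\tau_{B,\alpha H}$-semistable objects with phase in $(-1,0)$ to $\tau_{-B,\alpha H}$-semistable objects with phase in $(0,1)$, and conversely \cite{Mar17}.

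For small $\eps$, the central charges $Z'$ with $|Z'(x)-Z(x)|\leqslant\eps\|x\|$ lift uniquely to a continuous family of stability conditions, again satisfying (\ref{eq:support}) \cite[Theorem 1.2]{Bay19}. Applying \cite[Theorem 7.1]{Bri07} along a segment shows that the largest and smallest phases $\phi^\pm$ of any object vary by $O(\eps)$ in this family. For $\alpha\geqslant1$, twisting by a bounded divisor class changes $x$ by $O(\|x\|/\alpha)$. So for large $\alpha$, moving $B$ by $O(1)$, or tensoring an object by $K$, changes $\phi^\pm$ by $O(1/\alpha)$.

The next fact is well known.

\begin{lem}\label{lem:constant}
Let $(Z_t,\cP_t)$ be a path of stability conditions, and let $\phi_t$ be continuous. If $\operatorname{Im}(e^{-i\pi\phi_t}Z_t)$ is independent of $t$ up to a positive factor, then $\cP_t(\phi_t)$ and $\cP_t((\phi_t-1,\phi_t])$ are independent of $t$.
\end{lem}

\begin{proof}
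The stable factors of an object of $\cP_{t_0}(\phi_{t_0})$ remain stable of phase $\phi_t$ near $t_0$, and semistability is closed. This proves the first claim. For any object $X$, it follows that the conditions $\phi_t^+(X)=\phi_t$ and $\phi_t^-(X)=\phi_t-1$ are open and closed in $t$. The second claim follows by continuity.
\end{proof}

\subsection{Moduli stacks}
Stacks of objects carry their derived structure, with tangent complex $\RHom(X,X)[1]$. Such a stack is \emph{quasi-smooth} if $\Ext^{\geqslant3}(X,X)=0$ at every point. We use the following facts from \cite{Tod08}, \cite[\S\S~11, 20, 21]{BLM21}, and \cite[\S~7]{AHH23}. We apply them only to central charges that are rational up to $\mathrm{GL}_2(\mathbb R)$ and to noetherian hearts.
\begin{itemize}
\item Having phases in a given interval is an open condition in families, and Harder--Narasimhan polygons are upper semicontinuous. The stack of objects in the heart has affine diagonal.
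\item The stack $\cM_\tau(u)$ of semistable objects of class $u$ and fixed phase has finite type and a proper good moduli space.
\item Quot spaces in the heart are algebraic spaces and satisfy the valuative criterion of properness.
\end{itemize}

The relative dualizing complex $\omega_\pi$ of a quasi-smooth morphism $\pi$ is invertible and commutes with base change. For $\pi$ proper and representable, so does the trace map; see \cite[\S~2.2]{AG15} and \cite[\S~6.4]{Lur}. We include the usual argument identifying $\omega_\pi$.

\begin{lem}\label{lem:omega}
If $\pi\colon Q\to U$ is quasi-smooth with relative tangent complex $T$, then $\omega_\pi\cong(\det T)^{-1}[\rk T]$.
\end{lem}

\begin{proof}
Deformation to the normal stack \cite[\S~1.4]{Kha19} gives a quasi-smooth morphism over $[\mathbb A^1/\mathbb G_m]$, with source $Q\times[\mathbb A^1/\mathbb G_m]$. It restricts to $\pi$ over $1$, and to the zero section of the vector bundle stack $T[1]$ over $0$. A line bundle on the source is a filtered line bundle on $Q$ with a single jump, so its restrictions over $0$ and $1$ are isomorphic. We may thus assume that $\pi$ is the zero section. This is pulled back from the universal example over the smooth stack of two-term complexes, where the formula is the classical one.
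\end{proof}

\subsection{Removing unstable objects}
Let $\tau$ be a stability condition with heart $\cA=\cP((\phi-1,\phi])$, and let $\phi-1<\psi<\phi$. Let $f$ be a positive multiple of $\operatorname{Im}(e^{-i\pi\psi}Z)$. For $G\in\cA$, let $X(G)$ be the part of the Harder--Narasimhan filtration with phases $>\psi$. It is the smallest subobject of $G$ that maximizes $f$. For $e\in\K(S)$, possibly zero, let $\Theta_e$ be the line bundle with fibers $\det\RHom(G,e)^{-1}$.

\begin{lem}\label{lem:remove}
Let $\cX$ be a quasi-compact, quasi-smooth, open substack of the stack of objects of $\cA$ of a fixed class. For a constant $\kappa$, let $\cX^\circ\subset\cX$ be defined by $f(X(G))\leqslant\kappa$. Suppose that for all $G\in\cX\setminus\cX^\circ$, the objects $X=X(G)$ and $Y=G/X$ satisfy
\[
X\oplus Y\in\cX\qquad\text{and}\qquad\chi(X,Y)+\chi(X,e)<0 .
\]
Then the restriction $R\Gamma(\cX,\Theta_e)\to R\Gamma(\cX^\circ,\Theta_e)$ is an isomorphism.
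\end{lem}

\begin{proof}
Only finitely many classes $[X(G)]$ occur. Among those with the largest value of $f$, choose a class $x$ whose imaginary part with respect to the heart $\cA$ is smallest. If $f(x)\leqslant\kappa$, there is nothing to prove. Otherwise, let $\mathcal Z$ be the derived stack of pairs $X\subset G$ with $G\in\cX$ and $[X]=x$. By the choice of $x$, we always have $X=X(G)$, and so $\Hom(X,G/X)=0$. Thus $i\colon\mathcal Z\to\cX$ is proper, injective, and unramified, hence a closed immersion. Since $X\oplus Y\in\cX$, it is a $\Theta$-stratum in the sense of \cite{HL20}.

The quantization theorem (\cite[Lemma 2.8]{HL15}, \cite[Proposition 2.1.3]{HL20}) says that removing $\mathcal Z$ does not change $R\Gamma(\Theta_e)$ if $i^!\Theta_e$ has negative weight. Here $\mathbb G_m$ acts with weight $1$ on $X$ and weight $0$ on $Y$. Both $\cX$ and $\mathcal Z$ are quasi-smooth, as $\Ext^{\geqslant3}(X\oplus Y,X\oplus Y)=0$. By Lemma~\ref{lem:omega}, $i^!\Theta_e$ is a shift of $\Theta_e\otimes\det N$, where $N=\RHom(X,Y)[1]$ is the normal complex. Its weight is $\chi(X,e)+\chi(X,Y)<0$. The hypotheses still hold for $\cX\setminus\mathcal Z$, and we conclude by induction.
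\end{proof}

\subsection{A residue formula}
A perfect complex $W$ of rank $0$ and amplitude $[0,1]$ determines a section $\theta_W$ of $(\det W)^{-1}$. Locally, it is the determinant of the differential.

\begin{lem}\label{lem:residue}
Let $Q$ be a proper quasi-smooth derived algebraic space of virtual dimension $0$, with trace $\Tr\colon H^0(\omega_Q)\to\mathbb C$. Suppose $W$ has a section $w$ whose derived zero locus is a reduced point $z$. For $a\in H^0(\omega_Q\otimes\det W)$, we have $\Tr(a\,\theta_W)=0$ if and only if $a(z)=0$.
\end{lem}

\begin{proof}
The universal stack $\mathcal T$ of pairs $(W,w)$ has smooth charts
\[
\{(M,w)\in\operatorname{Mat}_{N\times N}\times\mathbb A^N\mid Mw=0\},
\]
which are complete intersections of dimension $N^2$. The locus $\mathcal T_0=\{w=0\}$ is smooth of the same dimension. By linkage, the annihilator of its ideal is generated by $\det M$. Hence $\theta_W$ factors as
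\[
\oo_{\mathcal T}\to\oo_{\mathcal T_0}\xrightarrow{\gamma}(\det W)^{-1},
\]
and $\gamma$ is the image of the first arrow under $R\mathcal Hom(-,(\det W)^{-1})$.

Pulling back to $Q$, we factor $\theta_W$ as $\oo_Q\to\oo_z\xrightarrow{\gamma}(\det W)^{-1}$. The hypothesis says that $dw\colon T_Q|_z\to W|_z$ is a quasi-isomorphism. So $Q\to\mathcal T$ is surjective on obstruction spaces at $z$. It is therefore quasi-smooth near $z$, and has finite Tor-dimension there. Consequently, $\gamma$ is still the dual of the nonzero map $\oo_Q\to\oo_z$. As $Q$ is Gorenstein, $\gamma\neq0$. Now $a\gamma\colon\oo_z\to\omega_Q$ equals $a(z)\gamma$, and Serre duality identifies $\Hom(\oo_z,\omega_Q)$ with $\mathbb C$ through the trace.
\end{proof}

\section{Bridgeland stability and slope stability}\label{sec:compare}

In this section and the next, $S$ and $\Sigma$ are as in Theorem~\ref{thm:main}. We show that for large $\alpha$ the Bridgeland moduli stacks are normal birational models of the stacks of sheaves.

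\begin{prop}\label{prop:compare}
There is a constant $\delta$ with the following property. Let $\tau=\tau_{B,\alpha H}$, where $H\in\Sigma$ is a polarization, $B$ and $\alpha^2$ are rational, and $\alpha\geqslant\delta$. Suppose
\[
\rk u>0,\qquad d(u)>0,\qquad |\xi(u)|\leqslant|K^\perp|\rk u,\qquad\Delta(u)\geqslant\delta .
\]
Then $\cM_\tau(u)$ is a non-empty, normal, irreducible, classical stack. For every polarization $H'\in\Sigma$, its objects are slope stable sheaves for $H'$ away from codimension $2$.
\end{prop}

\subsection{Normalization}\label{ss:normal}
Put $\kappa=\vartheta(u)/d(u)$. Then $\vartheta-\kappa d$ is the function $\vartheta$ attached to $B_1=B+\kappa H$ and $\alpha_1^2=\alpha^2+\kappa^2$. By Lemma~\ref{lem:constant}, we may move $(B,\alpha)$ along a semicircle to $(B_1,\alpha_1)$ without changing $\cM_\tau(u)$. Now $(\nu(u)-B_1)^2=2\Delta(u)+\alpha_1^2$, and $d(u)>0$ forces $H\cdot(\nu(u)-B_1)\geqslant\alpha_1$. So the direction of $\nu(u)-B_1$ is within $O(1/\alpha)$ of $H$. By the same lemma, we may replace $H$ by this direction. After slightly enlarging $\Sigma$, we are reduced to the case
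\begin{equation}\label{eq:normal}
B=\nu(u)-\mu H,\qquad\mu^2=\alpha^2+b^2,\qquad b^2=2\Delta(u),\qquad\mu,b>0 .
\end{equation}
Here $\vartheta(u)=0$ and $\xi(u)=0$. An object of $\Coh^B$ with $\vartheta=0$ is semistable exactly when all its subobjects have $\vartheta\leqslant0$.

Set $\eps=2/b+1/\alpha$ and
\[
m(x)=\frac{\mu\,d(x)-\alpha^2\rk x}{b},\qquad\lambda=m(u).
\]
Then $\lambda^2=\langle u,u\rangle$. For a class $x$ of rank $r$, the identity $m^2-d^2+\alpha^2r^2=\alpha^2(d-\mu r)^2/b^2$ gives
\begin{equation}\label{eq:square}
\langle x,x\rangle\leqslant m(x)^2-|\xi(x)|^2-2r\vartheta(x).
\end{equation}
Torsion sheaves have $m\geqslant d$. If $d\geqslant\alpha|r|$, then $m\geqslant\alpha b|r|/(\mu+\alpha)$, so $|r|\leqslant\eps m$. For two such classes we have $r_1d_2-r_2d_1=(b/\mu)(r_1m_2-r_2m_1)$, and (\ref{eq:rr}) becomes
\begin{equation}\label{eq:error}
\chi(x_1,x_2)=-\langle x_1,x_2\rangle+O\big(\eps m_1m_2+|r_1||\xi_2|+|r_2||\xi_1|\big).
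\end{equation}

\subsection{Locus of objects that are not slope semistable sheaves}\label{ss:codim}
Let $E\in\Coh^B$ be semistable with $\vartheta(E)=0$. We filter $E$ so that its factors are, in order:
\begin{enumerate}[(i)]
\item the shifts of the slope Harder--Narasimhan factors of $\mathcal H^{-1}(E)$;
\item the zero-dimensional torsion of $\mathcal H^0(E)$, of length $k$;
\item the pure quotient $T$ of the torsion of $\mathcal H^0(E)$, with first Chern class $C$;
\item the slope Harder--Narasimhan factors of the torsion-free quotient of $\mathcal H^0(E)$.
\end{enumerate}
Let $I$ index the factors in (i) and (iv). Write $f_i$ for their classes and $r_i,d_i,\xi_i,\vartheta_i,m_i$ for their invariants.

Every initial sum of the values of $\vartheta$ is $\leqslant0$, and every final sum is $\geqslant0$. Apply the Bogomolov inequality to the first factor in (i) and the last factor in (iv). It shows that $d_i\geqslant\alpha|r_i|$ for these, hence for all $i\in I$. Put
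\[
m'=\sum_Im_i,\qquad m_*=\max_Im_i,\qquad\Xi=\sum_I\frac{|\xi_i|^2}{m_i}.
\]
The weights $|r_i|/m_i$ decrease along (i) and increase along (iv). Summation by parts gives $\sum_Ir_i\vartheta_i/m_i\geqslant k/m_*$. From (\ref{eq:square}) and the Bogomolov inequality, we obtain
\begin{equation}\label{eq:convex}
0\leqslant\sum_I\langle f_i,f_i\rangle\leqslant m_*\sum_I\frac{\langle f_i,f_i\rangle}{m_i}\leqslant m_*(m'-\Xi)-2k .
\end{equation}
In particular $\Xi\leqslant m'$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\Big|\sum_I\xi_i\Big|^2\leqslant m'\Xi\leqslant m'^2 .
\end{equation}

\begin{lem}\label{lem:codim}
For small $\eps$, the objects of $\cM_\tau(u)$ that do not lie in $\cS_H(u)$ form a locus of dimension at most $-\chi(u,u)-2$.
\end{lem}

\begin{proof}
Fix the classes of the factors, and let $-\chi(u,u)-N$ be the dimension of the corresponding locus. We have $\lambda=m'+m_T$ and $\xi_T=-\sum_I\xi_i$. Thus $\lambda-d_T\geqslant m'\geqslant|\xi_T|$. So $\lambda H-C$ lies in the closed positive cone, and Lemma~\ref{lem:torsion} applies to $T$. The stack of zero-dimensional sheaves of length $k$ has dimension $k$. The vanishing required in (\ref{eq:count}) follows from Serre duality and $K\cdot H<0$.

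Let $\mathrm{Err}$ be the sum of the error terms in (\ref{eq:error}) over all pairs of factors, together with the term $O(d_T)$ in Lemma~\ref{lem:torsion}. Then
\[
2N\geqslant\lambda^2-\sum_I\langle f_i,f_i\rangle+C^2-2k-2\lambda d_T+2c\,d_T(\lambda-d_T)-2\,\mathrm{Err}.
\]
Put $\Upsilon=m'(m'-m_*)+m_*\Xi$. Using (\ref{eq:convex}), $C^2=d_T^2-|\xi_T|^2$, and $\lambda-d_T=m'+(m_T-d_T)$, we get
\[
2N\geqslant(\Upsilon-|\xi_T|^2)+2c\,m'm_T-2\,\mathrm{Err}.
\]
Since $\Xi\leqslant m'$, we have $\Upsilon\geqslant m'\Xi\geqslant|\xi_T|^2$. By (\ref{eq:kleiman}) and (\ref{eq:cs}), $|\xi_T|^2=O(m'm_T)$. Keeping only a small fraction of the first bracket, we obtain, for a smaller $c$,
\[
N\geqslant c(\Upsilon+m'm_T)-\mathrm{Err}.
\]

The pairs involving $T$ contribute $O(\eps m'm_T)$ to $\mathrm{Err}$. So does $d_T$, because $m'\geqslant1/\eps$. The zero-dimensional factor contributes nothing. Since $|\xi_i|\leqslant m_i+|\xi_i|^2/m_i$, the pairs within $I$ contribute
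\[
O(\eps)\sum_I(m_i+|\xi_i|)(m'-m_i)=O(\eps)\big(m'(m'-m_*)+m'\Xi\big)=O(\eps\Upsilon).
\]
Hence $N\geqslant\frac c2(\Upsilon+m'm_T)$. If $E\notin\cS_H(u)$, then $|I|\geqslant2$ or $T\ne0$, because $k=0$ when (i) is absent. In the first case $\Upsilon\geqslant\eps^{-2}$, and in the second $m'm_T\geqslant c/\eps$. Thus $N\geqslant2$.
\end{proof}

The stack $\cM_\tau(u)$ is quasi-smooth, since $\Ext^3(E,E)^*=\Hom(\mathcal H^0(E),\mathcal H^{-1}(E)K)=0$. By Lemma~\ref{lem:codim} it has the expected dimension, so it is a classical local complete intersection. Away from codimension $2$, it is open in the smooth irreducible stack $\cS_H(u)$. Together with Lemma~\ref{lem:slope}, this proves all of Proposition~\ref{prop:compare} except non-emptiness.

\subsection{Non-emptiness}
Suppose $u=x+y$, where $x$ and $y$ are classes of nonzero semistable objects of $\Coh^B$ with $\vartheta=0$. By (\ref{eq:square}),
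\[
2\langle x,y\rangle\geqslant\lambda^2-m(x)^2-m(y)^2=2m(x)m(y).
\]
By (\ref{eq:kleiman}) and (\ref{eq:cs}), $|\xi(x)|=O(m(x))$, and likewise for $y$. So (\ref{eq:error}) gives $\chi(x,y)<0$.

Now decrease $\mu$ in (\ref{eq:normal}) from infinity to its given value. A slope stable sheaf of class $u$ is $\tau$-semistable for $\mu\gg0$, by the large volume limit \cite[\S~6]{MS17} and \S~\ref{ss:normal}. After that, there are finitely many walls to cross. Suppose $\cX=\cM_\tau(u)$ is non-empty on a wall. Decreasing $\alpha$ slightly, with $B$ fixed, keeps the heart and moves into the next chamber. For this new stability condition, the part $X(E)$ of $E\in\cX$ with phases above that of $u$ is $\tau$-semistable with $\vartheta=0$, and so is $E/X(E)$. Lemma~\ref{lem:remove} applies with $e=0$ and $\kappa=0$. It gives $H^0(\cX^\circ,\oo)=H^0(\cX,\oo)\neq0$, so the next chamber has semistable objects. This completes the proof of Proposition~\ref{prop:compare}.

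\section{Strange duality}\label{sec:sd}

We now prove Theorem~\ref{thm:main}. Let $e=\sigma$ and $g=\rho^\vee$, of ranks $s$ and $r$. Write $\nu(e)-\nu(g)=\ell H$ with $H^2=1$. Then $\chi(g,e)=0$, and for large $\delta$ the numbers
\[
N_g=-\chi(g,g),\qquad N_e=-\chi(e,e),\qquad\Omega=-\chi(e,g)=-rs\ell\,K\cdot H
\]
are positive.

\subsection{The stability condition of an orthogonal pair}
Define $R_g,R_e>0$ by $R_g^2=2\Delta(g)-2+K^2/4$ and $R_e^2=2\Delta(e)-2+K^2/4$. Let $\eps=1/\min(R_g,R_e)$, which is small when $\delta$ is large. Orthogonality gives $R_g^2+R_e^2=\ell^2+O(\ell)$. So there is a triangle with sides $R_g,R_e,\ell$, whose angle opposite to $\ell$ is $\pi/2+O(\eps)$. Define $\beta$ and the height $\alpha>0$ by
\[
\alpha^2=R_g^2-\beta^2=R_e^2-(\ell-\beta)^2 .
\]
Then $1/\alpha=O(\eps)$. Put
\[
B=\nu(g)+\tfrac12K+\beta H,\qquad\tau=\tau_{B,\alpha H}=(Z,\cP).
\]
Both $B$ and $\alpha^2$ are rational. By Riemann--Roch,
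\begin{equation}\label{eq:functionals}
\chi(g,x)=r\big(\vartheta(x)+\beta d(x)\big),\qquad\chi(e,x)=s\big(\vartheta(x)-(\ell-\beta)d(x)\big).
\end{equation}
Thus $\chi(g,-)=L_g\circ Z$ and $\chi(e,-)=L_e\circ Z$, for independent real linear functions $L_g,L_e$ on $\mathbb C$. We also find
\[
Z(g)=r(\alpha-i\beta)(1+O(\eps)),\qquad Z(e)=s(\alpha+i(\ell-\beta))(1+O(\eps)).
\]
So the phases satisfy $\phi(e)-\phi(g)=\frac12+O(\eps)$. The numbers $\|g\|$, $|Z(g)|$, and $\sqrt{N_g}$ have bounded ratios, and likewise for $e$. By (\ref{eq:rr}),
\begin{equation}\label{eq:skew}
\chi(x,y)-\chi(y,x)=O(\eps\|x\|\|y\|),\qquad\text{so}\qquad\Omega=O(\eps\sqrt{N_gN_e}).
\end{equation}
Finally, (\ref{eq:functionals}) gives $\ell\,d(x)=\chi(g,x)/r-\chi(e,x)/s$. In particular,
\begin{equation}\label{eq:degrees}
d(e)>0,\qquad d(gK)<0,\qquad\ell\,d(g)=\frac\Omega s-\frac{N_g}r .
\end{equation}

Let $v=g+e$. Define $\lambda_1>0$ and $\lambda_2\geqslant0$ by
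\[
\lambda_1=\min(\Omega/N_g,\,s/r),\qquad\lambda_1N_g+\lambda_2N_e=\Omega,
\]
and put $e'=e-\lambda_1g$ and $g'=g-\lambda_2e$. By (\ref{eq:degrees}), $\lambda_2>0$ exactly when $d(g)>0$. The following inequality will control every wall.

\begin{lem}\label{lem:hodge}
If $x+y=v$, then
\[
\chi(x,y)\leqslant-\frac{\chi(x,g')\chi(g,y)}{N_g}-\frac{\chi(x,e)\chi(e',y)}{N_e}.
\]
\end{lem}

\begin{proof}
Write $y=pg+qe-k$ with $Z(k)=0$. Then $p=-\chi(g,y)/N_g$ and $q=-(\chi(e,y)+p\Omega)/N_e$. Since $x-k$ is a combination of $g$ and $e$, we have $\chi(x,k)=\chi(k,k)$. Therefore
\[
\chi(x,y)=p\chi(x,g)+q\chi(x,e)-\chi(k,k).
\]
The first two terms add up to the right side of the claim, because $\lambda_1N_g+\lambda_2N_e=\Omega$. By the Hodge index theorem, $\chi(k,k)=|\xi(k)|^2+(\alpha^2+1)(\rk k)^2\geqslant0$.
\end{proof}

We work in the heart
\[
\cA=\cP((\phi(e)-1,\phi(e)]).
\]
Its imaginary part is a multiple of the integer-valued function $-\chi(g,-)$, so it is noetherian. Every object of $\cA$ of class $e$ is semistable.

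Put $\phi_1=\max(\phi(eK),0)=\phi(e)+O(\eps)$. Since $\chi(g,eK)=-\Omega<0$ and $d(e)>0$, we have $\phi_1<\phi(e)$.

\begin{lem}\label{lem:top}
\begin{enumerate}[(a)]
\item A general $E_1\in\cM_\tau(e)$ satisfies $E_1K\in\cP(\leqslant\phi_1)$.
\item If $X\neq0$ and $XK\in\cP([\phi(g)-\frac14,\phi_1])$, then $\chi(X,g')<0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition~\ref{prop:compare}, $E_1$ is a general slope stable sheaf. If $d(eK)\leqslant0$, then $E_1K\in\Coh^B[-1]\subset\cP(\leqslant0)$. Otherwise, the same proposition for $eK$ shows that $E_1K$ is $\tau$-semistable. This proves (a).

For (b), write $\chi(X,g')=\chi(g',XK)$. By (\ref{eq:skew}), $L_g-\lambda_2L_e$ is negative on the phases in an interval $(\phi'-1,\phi')$, where $\phi'=\phi(e)+O(\eps)$. We need $\phi_1<\phi'$. If $\lambda_2=0$, then $\phi'=\phi(e)$. If $\lambda_2>0$, then $d(g)>0$, so $d(eK)>0$ and $\phi_1=\phi(eK)$. In this case the claim follows from $\chi(g',eK)=-\lambda_1N_g<0$.
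\end{proof}

\subsection{Extension of sections}
For $0\leqslant t\leqslant1$, define the affine function
\[
h_t(x)=t\,\chi(e',v-x)-(1-t)\chi(x,e).
\]
Let $\cG_t$ be the stack of objects $G\in\cA$ of class $g$ such that
\begin{enumerate}[(i)]
\item $GK\in\cP(\leqslant\phi_1)$, and
\item $h_t(X)\leqslant0$ for all subobjects $X\subset G$ in $\cA$.
\end{enumerate}
By (i) and Serre duality, $\cG_t$ is quasi-smooth. Note that $\cG_0\cap\cG_1\subset\cG_t$ for all $t$.

To interpret (ii), let $\tau_t$ be the deformation of $\tau$ with central charge
\[
Z_t(x)=Z(x)+(1-t)\frac{\chi(e,x)-\chi(x,e)}{N_e}\,Z(e).
\]
By (\ref{eq:skew}) and \S~\ref{ss:stab}, it exists and its phases are within $O(\eps)$ of those of $\tau$. We have
\[
L_g\circ Z_t=\chi(g,-),\qquad L_e\circ Z_t=t\chi(e,-)+(1-t)\chi(-,e).
\]
By Lemma~\ref{lem:constant}, $\cA$ is a heart for every $\tau_t$. The linear part $f_t$ of $h_t$ is a linear function of $Z_t$, with $f_t(e)=N_e$ and $0\leqslant f_t(g)\leqslant\Omega$. So it changes sign from negative to positive at a phase $\psi_t=\phi(g)+O(\eps)$. Let $X_t(G)$ be the part of $G$ with $\tau_t$-phases $>\psi_t$. Condition (ii) says that $h_t(X_t(G))\leqslant0$. This is a bound on the Harder--Narasimhan polygon, so $\cG_t$ is open and quasi-compact.

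\begin{lem}\label{lem:start}
The stack $\cG_0$ is classical, normal, irreducible, and non-empty. Away from codimension $2$, its objects are the derived duals of sheaves of class $\rho$ that are slope stable for $H_0$.
\end{lem}

\begin{proof}
For $t=0$, condition (ii) is $\tau_0$-semistability, and it implies (i). The central charge of $\tau_{B-K,\alpha H}$ is $Z'(x)=Z(xK)$, and $L_e\circ Z'=\chi(-,e)=L_e\circ Z_0$. Applying Lemma~\ref{lem:constant} to the segment from $Z_0$ to $Z'$ identifies $\cG_0$ with the stack of $\tau_{B-K,\alpha H}$-semistable objects of class $g$. Since $d(gK)<0$, we can dualize and apply Proposition~\ref{prop:compare} to $\rho$.
\end{proof}

\begin{prop}\label{prop:extend}
There is an isomorphism $H^0(\cG_0,\Theta_e)\cong H^0(\cG_1,\Theta_e)$ which is compatible with restriction to $\cG_0\cap\cG_1$.
\end{prop}

\begin{proof}
The $\tau_{t'}$-polygons of the objects of $\cG_{t'}$ are bounded uniformly in $t'$. Phases move by only $O(\eps)$, so their $\tau_t$-polygons are also uniformly bounded. By the support property, the classes $x=[X_t(G)]$, for all $t,t'$ and all $G\in\cG_{t'}$, form a finite set. Divide $[0,1]$ at finitely many rational points so that each $h_t(x)$ has constant sign on each open interval. Then $\cG_t$ is constant on such an interval, and it is contained in $\cG_{t_0}$ for each endpoint $t_0$. It suffices to verify the hypotheses of Lemma~\ref{lem:remove} for $\cG_t\subset\cG_{t_0}$ and the stability condition $\tau_t$.

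Let $G\in\cG_{t_0}\setminus\cG_t$. Put $X=X_t(G)$ and $Y=G/X$, and let $x=[X]$ and $y=v-x=[Y]+e$. We have $h_t(x)>0$ and $h_{t_0}(x)\leqslant0$, so $h_{t_0}(x)=0$. Since $h_t(0)\leqslant0$ and $h_t(g)\leqslant0$, both $X$ and $Y$ are nonzero.

The phases of $YK$ are at most $\phi(g)+O(\eps)$. The triangle $YK[-1]\to XK\to GK$ then shows that $X\oplus Y$ satisfies (i). Since $X$ maximizes $f_{t_0}$, its $\tau_{t_0}$-phases are $\geqslant\psi_{t_0}$ and those of $Y$ are $\leqslant\psi_{t_0}$. So $X$ also maximizes $f_{t_0}$ among the subobjects of $X\oplus Y$. Thus $X\oplus Y\in\cG_{t_0}$.

It remains to show that $\chi(X,Y)+\chi(X,e)=\chi(x,y)$ is negative. We have $\chi(x,g')<0$ by Lemma~\ref{lem:top}(b). We have $\chi(g,y)=\chi(g,Y)<0$, because $Y$ has phases in $(\phi(e)-1,\phi(e))$. The equation $h_{t_0}(x)=0$ gives $\chi(x,e)\chi(e',y)\geqslant0$. Now Lemma~\ref{lem:hodge} gives $\chi(x,y)<0$.
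\end{proof}

\subsection{Quot spaces}
We choose a family $U$ of objects of class $g$, according to the sign of $d(g)$.

If $d(g)<0$, let $U=\cM_\tau(g)$. It is described by dualizing Proposition~\ref{prop:compare}. Here $\chi(e',g)=0$ and $\chi(e',e)<0$, so $\chi(e',-)\leqslant0$ on $\cP([\phi(g),\phi(e)])$.

If $d(g)\geqslant0$, let $U$ parametrize the derived duals $G=F^\vee$ of the sheaves $F$ of class $\rho$ that are Gieseker semistable for $H$. Such a $G$ is built from the slope semistable bundle $F^*$ and a zero-dimensional sheaf in degree $1$. So $G\in\cP(\geqslant0)$, and $G$ becomes semistable of phase $0$ when $B$ is moved by $(d(g)/r)H$. This move is $O(1)$, because $d(gK)<0$. Here $\chi(e',-)=-s\ell\,d$, so $\chi(e',-)\leqslant0$ on $\cP([0,\phi(e)])$.

In both cases, $U$ is an integral stack with a proper good moduli space, and it contains $F^\vee$ for general $F\in M(\rho)$. Its objects have phases $\phi(g)+O(\eps)$, so they lie in $\cA$.

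Fix $E_1$ as in Lemma~\ref{lem:top}(a). Let $\pi\colon Q\to U$ be the derived Quot space whose fiber $Q_G$ parametrizes exact sequences in $\cA$
\[
0\to G'\to G\oplus E_1\to E'\to0,\qquad[E']=e .
\]

\begin{lem}\label{lem:quot}
At every point of $Q$, we have $E'\in\cM_\tau(e)$ and $G'\in\cG_1$. The morphism $\pi$ is proper and quasi-smooth of relative virtual dimension $0$. Its dualizing complex is the pullback of $\Theta_e\boxtimes\Theta_\rho$ from $\cG_1\times\cM_\tau(e)$.
\end{lem}

\begin{proof}
The quotients $E'$ are semistable, hence bounded, so $\pi$ is proper. The objects $E'K[-1]$, $GK$, and $E_1K$ lie in $\cP(\leqslant\phi_1)$, so $G'$ satisfies (i). For $X\subset G'$, the class $v-[X]$ is that of a quotient of $G\oplus E_1$, whose phases lie in $[\phi^-(G),\phi(e)]$. By the choice of $U$, this gives $h_1(X)=\chi(e',v-[X])\leqslant0$.

The relative tangent complex is $\RHom(G',E')$, which has rank $\chi(g,e)=0$. It has amplitude $[0,1]$, by Serre duality and $\phi_1<\phi(e)$. By Lemma~\ref{lem:omega}, $\omega_\pi\cong\det\RHom(G',E')^{-1}$. A rational surface has a full exceptional sequence. Decomposing both universal families with respect to it, and using $\det(W_1\otimes W_2)\cong(\det W_1)^{\rk W_2}\otimes(\det W_2)^{\rk W_1}$, identifies this line bundle with $\det\RHom(G',e)^{-1}\otimes\det\RHom(g,E')^{-1}$.
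\end{proof}

\subsection{Bijectivity of the strange morphism}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Non-emptiness follows from Lemma~\ref{lem:slope}. Let $a\in H^0(M(\rho),\Theta_\sigma)$. By Lemma~\ref{lem:start}, it determines a section of $\Theta_e$ on $\cG_0$. By Proposition~\ref{prop:extend}, it then determines a section $\tilde a$ on $\cG_1$, which depends linearly on $a$. For $b\in H^0(\cM_\tau(e),\Theta_\rho)$, the product $\tilde a\,b$ pulls back to a section of $\omega_\pi$. Its relative trace is a regular function on $U$, hence a constant. We obtain a bilinear form
\[
R(a,b)=\Tr_{Q_G}(\tilde a\,b),\qquad\text{independent of }G\in U .
\]

Let $F\in M(\rho)$ be general and put $G=F^\vee$. Then $G$ lies in $U$ and in $\cG_0$. It also lies in $\cG_1$, being the kernel of $G\oplus E_1\to E_1$. Thus $\tilde a(G)=a(F)$. For $E'\in\cM_\tau(e)$, the complex $W=\RHom(G,E')$ has amplitude $[0,1]$. It defines a section $\theta_F$ of $\Theta_\rho$ on $\cM_\tau(e)$, which agrees with $\theta(-,F)$ on stable sheaves.

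On $Q_G$, the composition $G\to G\oplus E_1\to E'$ is a section of $W$. Its derived zero locus parametrizes the surjections $E_1\to E'$ with $[E']=e$. These are isomorphisms, so the zero locus is a single reduced point, at which $G'=G$. By Lemma~\ref{lem:residue},
\[
R(a,\theta_F)=0\quad\Longleftrightarrow\quad a(F)=0 .
\]

Let $\Lambda$ be the span of the $\theta_F$ for general $F$. Since $M(\rho)$ is integral, $a\mapsto R(a,-)$ embeds $H^0(M(\rho),\Theta_\sigma)$ into $\Lambda^*$. By Proposition~\ref{prop:compare}, the integral stacks $\cM_\tau(e)$ and $M(\sigma)$ share a dense open substack. So $\Lambda$ is isomorphic to the image of $\SD_{\sigma,\rho}$. Therefore
\[
h^0(M(\rho),\Theta_\sigma)\leqslant\rk\SD_{\sigma,\rho},
\]
and $\SD_{\sigma,\rho}$ is injective. The hypotheses are symmetric in $\sigma$ and $\rho$, so its transpose $\SD_{\rho,\sigma}$ is injective as well.
\end{proof}

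\begin{rem}\label{rem:nonzero}
The two spaces are nonzero, for example, if $\rho$ is a multiple of a rank one class $[L\otimes I_W]$ and $\Delta(\sigma)\geqslant\Delta(\rho)$. Choose line bundles $L_i$ for $\sigma$ as in the proof of Lemma~\ref{lem:slope}. Then $L_i\otimes L$ has no higher cohomology, and $\chi(L_i\otimes L)-|W|=\Delta(\sigma)+O(\ell)>0$. For $W$ general and general sets $Z_i$ of these cardinalities, $\bigoplus L_i\otimes I_{Z_i}$ has class $\sigma$, and its tensor product with $L\otimes I_W$ is acyclic. By the same proof, this sheaf and the direct sums of copies of $L\otimes I_W$ deform to stable sheaves. So $\theta\neq0$.
\end{rem}

\section{Failure of a uniform bound}\label{sec:failure}

We produce more sections than the conjecture allows by restricting to a curve whose genus is large compared with its self-intersection.

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
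Let $L$ be the class of a line, and let $\Gamma$ be the strict transform of the quartic. It has genus $3$, with $\Gamma^2=1$ and $K+\Gamma=L$. As the points are very general, $\operatorname{Pic}S\to\operatorname{Pic}\Gamma$ is injective. So no curve is disjoint from $\Gamma$, and $\Gamma$ is ample. We have $\chi(\oo(b\Gamma))=\frac12(b^2-3b)+1$. For $b\gg0$, put
\[
w=\chi(\oo(b\Gamma)),\qquad z=\chi(\oo(4b\Gamma))-w\leqslant8b^2 .
\]
Let $\sigma=[I_Z(4b\Gamma)]$ and $\rho=[I_W]$, where $Z$ and $W$ have lengths $z$ and $w$. These classes are orthogonal, and their discriminants $z$ and $w$ tend to infinity with $b$.

By Lemma~\ref{lem:slope} and Walter's theorem, $M(k\rho)$ is dense in the irreducible stack $\cS_{H_0}(k\rho)$ for all $k$. This stack contains every subsheaf of $\oo^k$ of colength $kw$. For general $Z$ and $W$, the sheaves $I_{Z\cup W}(4b\Gamma)$ and $I_W(b\Gamma)$ are acyclic. Evaluating at $I_W^{\oplus k}$, we see that $\SD_{\sigma,k\rho}\neq0$ and that $\theta(\oo(b\Gamma),-)$ is a nonzero section on $M(k\rho)$.

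We claim that restriction to $\Gamma$ defines a dominant rational map from $M(k\rho)$ to the moduli space $SU_\Gamma(k)$ of bundles with trivial determinant. Let $F$ be the kernel of a surjection $\oo^k\to\bigoplus\oo_p$, given by one covector at each of $kw$ general points. Use each of the $k$ coordinate covectors, and also their sum, at three or more points. A map $F\to F(L)$ is a matrix of linear forms which has the chosen covector as an eigenvector at each $p$. These $k+1$ covectors are then eigenvectors everywhere, so the matrix is scalar. By Serre duality, the traceless part of $\Ext^2(F,F(-\Gamma))$ vanishes. Hence the deformations of $F$ map submersively to those of $F|_\Gamma$ with fixed determinant. This proves the claim.

Put $n=3b$, and let $T$ range over the moduli space $U_\Gamma$ of semistable bundles on $\Gamma$ with rank $n$ and $\chi=0$. By strange duality for curves \cite{MO07}, the theta functions of the bundles $T$ span a space of sections on $SU_\Gamma(k)$ of dimension $h^0(U_\Gamma,\Theta^{\otimes k})$. Here $\Theta$ is ample and $\dim U_\Gamma=2n^2+1$.

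In $\K(S)$ we have $\sigma=[T]+[\oo(b\Gamma)]$. For $F\in M(k\rho)$, both $R\Gamma(T\otimes^LF)$ and $R\Gamma(F(b\Gamma))$ lie in degrees $0$ and $1$. So the products $\theta(T,-)\,\theta(\oo(b\Gamma),-)$ are global sections of $\Theta_\sigma$. By dominance,
\[
h^0(M(k\rho),\Theta_\sigma)\geqslant h^0(U_\Gamma,\Theta^{\otimes k}),
\]
and the right side grows like $k^{18b^2+1}$. On the other hand, the coarse space of $M(\sigma)$ is the Hilbert scheme $S^{[z]}$, of dimension at most $16b^2$. Thus $h^0(M(\sigma),\Theta_\rho^{\otimes k})$ grows at most like $k^{16b^2}$, and the two dimensions differ for $k\gg0$.
\end{proof}

\end{document}
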